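# Global Solutions of Weak Shock Reflection by Wedges for the Isentropic Euler Equations, up to and beyond the Sonic Angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The curved part of a shock reflected from a wedge creates vorticity, which becomes singular in the subsonic region. The global theory of regular reflection has therefore been developed for potential flow and other simplified models. We prove von Neumann's sonic conjecture for the isentropic Euler equations with $1<\gamma\le2$ and weak incident shocks. Below a threshold strength independent of the wedge angle, a global regular reflection with a convex reflected shock exists for every angle between the sonic angle and $\pi/2$. It also exists on an interval of smaller angles, where the flow behind the reflection point is subsonic. We construct the shock together with a pressure field that has no critical points. Near the wedge vertex, a geometric estimate on the level sets of the Bernoulli function keeps the flow subsonic despite the unbounded vorticity.

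## 1. Introduction

We study the reflection of a plane shock by a wedge in an inviscid gas. Von Neumann [23] determined when two shocks can meet at a wall, and asked when this local pattern extends to a global flow. His *sonic conjecture* says that it does whenever the flow behind the reflection point is supersonic relative to that point; see [7]. For potential flow, Chen–Feldman [6] obtained the first global solutions, for wedge angles near $\pi/2$. Potential flow, however, suppresses the vorticity created by a curved shock. For the Euler equations, Serre [22] found formally, and Chen–Feldman–Xiang [9] proved, that the velocity of a regular reflection cannot lie in $H^1$. We know of no published existence theorem for these equations.

The isentropic Euler equations are
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\qquad p=\rho^\gamma/\gamma. \tag{1.1}$$
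The enthalpy and the sound speed are given by $h=\rho^{\gamma-1}/(\gamma-1)$ and $c^2=(\gamma-1)h$. A vertical shock separates state (0), $(\rho_0,0)$, from state (1), $(\rho_1,u_1)=(1,(\varepsilon,0))$, where $\rho_0<1$. Thus $\varepsilon$ measures its strength. By symmetry we work in the sector $\Lambda=\{\theta_w<\varphi<\pi\}$, where $(r,\varphi)$ are polar coordinates at the wedge vertex $P_3$. We call its two sides, the wedge and the axis, the *walls*.

**Problem 1 (Initial-Boundary Value Problem).** *Find an entropy solution of (1.1) in $\Lambda$ with $u\cdot\nu=0$ on the walls, equal at $t=0$ to state (0) for $x_1>0$ and to state (1) for $x_1<0$.*

For solutions depending only on $\xi=\mathbf x/t$, set $U=u-\xi$. Then
$$\operatorname{div}(\rho U)+2\rho=0,\qquad \operatorname{div}(\rho U\otimes U)+\nabla p+3\rho U=0. \tag{1.2}$$

**Problem 2 (Boundary Value Problem).** *Find a bounded entropy solution of (1.2) in $\Lambda$ with $U\cdot\nu=0$ on the walls, equal to the incident shock outside a bounded set.*

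The incident shock meets the wedge at a point $P_0$. There the local theory gives a weak reflected shock $S_2$ and a constant state (2). This state is supersonic at $P_0$ when $\theta_w$ exceeds the *sonic angle* $\theta_s$, where
$$\theta_s^2=\big(1+\tfrac{\sqrt5}2\big)(\gamma+1)\varepsilon+O(\varepsilon^2),\qquad 1+\tfrac{\sqrt5}2=2.118\ldots$$
In that case the sonic circle of state (2) meets $S_2$ at $P_1$ and the wedge at $P_4$. If $\theta_w\le\theta_s$, we put $P_1=P_4=P_0$. The reflected shock curves from $P_1$ to a point $P_2$ on the axis, and $\Omega$ denotes the region $P_1P_2P_3P_4$.

**Main Theorem.** *Let $1<\gamma\le2$ and $r_*>0$. There is $\varepsilon_0=\varepsilon_0(\gamma,r_*)>0$ such that, whenever*
$$0<\varepsilon\le\varepsilon_0,\qquad \theta_c:=\sqrt{2.1(\gamma+1)\varepsilon}\le\theta_w<\pi/2,$$
*Problem 2, and hence Problem 1, has a solution with the following properties.*

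1. *It equals state (0) ahead of the incident shock, state (1) between the two shocks, and state (2) in $P_0P_1P_4$. The reflected shock $P_0P_1P_2$ is a convex $C^{1,1}$ curve, orthogonal to the axis at $P_2$.*
2. *In $\overline\Omega\setminus B_{r_*}$ it is continuous, and it is Lipschitz if $\theta_w\ne\theta_s$. It agrees with state (2) on $P_1P_4$ and is strictly subsonic elsewhere in this set. Its vorticity is not identically zero.*
3. *$(\rho,u)\in W^{1,s}(\Omega)$ for every $s<2$, and $\rho>0$ and $|U|<c$ almost everywhere in $\Omega$.*
4. *As $\theta_w\to\pi/2$, it converges in $L^1_{loc}$ to the normal reflection.*

Since $\theta_c<\theta_s$, the theorem gives the sonic conjecture for weak shocks. It also shows that existence of regular reflection does not end at the sonic angle. We do not reach the detachment angle, whose square is asymptotic to $2(\gamma+1)\varepsilon$. We do not prove uniqueness, exclude vacuum on a null set near the vertex, or treat the non-isentropic system.

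There are three main difficulties.

First, the problem is not a regular perturbation of linear acoustics. The ellipticity degenerates along the whole outer boundary, and the flow near $P_1$ stays nonlinear as $\varepsilon\to0$. We use the equation for the pressure, and a shock condition stating that $\nabla h$ is the curvature times a known vector. We seek $\nabla h$ as a complex exponential, so that convexity is built into the iteration.

Second, the vorticity grows exponentially along streamlines and is only in weak $L^2$. This does not bound the velocity. We combine a minimum principle for the pressure with the observation that the gas moves slowly along most of the boundary of each sublevel set of the Bernoulli function.

Third, these two constructions use different formulations. They must be matched without creating critical points of the pressure.

For potential flow, the theory up to detachment is in [7]; see also [13, 14] on the sonic criterion, [2] on regularity, and [8] on convexity. The weak-shock asymptotics are due to Keller–Blank [19], Hunter–Keller [18], and Morawetz [21].

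We borrow several ideas. The maximum principle for the pressure is in Serre [22]. Pressure equations with barriers were used for model systems in [4, 5, 24]. The parabolic scaling at the sonic arc comes from [6], and moving this arc inward comes from Elling–Liu [15]. The logarithm of the gradient is the unknown in Levi-Civita's method for free streamlines [20]. The renormalized vorticity identity appears in [9, 22], and weak Lebesgue bounds for self-similar incompressible vorticity appear in Choi [10].

In §2 and §3 we collect the equations and the local theory. In §4 and §5 we reformulate the problem and set up the iteration. The a priori estimates are in §6 and §7. In §8 we find a fixed point and remove the matching cutoff, and in §9 we prove the Main Theorem. The Appendix contains three linear estimates.

## 2. Self-Similar Solutions of the Euler Equations

### 2.1. The equation for the enthalpy

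Put $k=(\gamma+1)/2$, $q=|U|$, $M=q/c$, $B=h+q^2/2$, and $\omega=\operatorname{curl}u$. Then $c^2-q^2=2kh-2B$. Away from shocks, the momentum equation reads
$$\nabla B+U+\omega U^\perp=0. \tag{2.1}$$
Where $q>0$, write $U=qe$, $e=(\cos\theta,\sin\theta)$, $n=e^\perp$, and $A=I-M^2e\otimes e$. Subscripts denote directional derivatives. System (1.2) is equivalent to
$$B_e=-q,\qquad \nabla\theta=\Theta:=\Big(\frac{A\nabla h}{q^2}-\frac eq\Big)^\perp . \tag{2.2}$$
Taking the curl gives
$$\mathcal Lh:=\operatorname{div}(A\nabla h)-\frac q{c^2}h_e+\frac2{q^2}\big(A\nabla h\cdot\nabla h-B_nh_n\big)=0. \tag{2.3}$$
Conversely, let $B,\theta$ be any Lipschitz functions, let $q^2=2(B-h)$, and suppose $\mathcal Lh=0$. Using $\operatorname{div}e=\theta_n$, we find
$$\operatorname{curl}\Theta=-\frac{\theta_n-\Theta\cdot n}{q}+(B_e+q)\Big(\frac1{q^3}-\frac{2(1-M^2)h_e}{q^4}\Big). \tag{2.4}$$
The linearization of $\mathcal L$ at $(\rho,u)=(1,0)$ is
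$$L_0=\Delta-\mathcal D(\mathcal D+1),\qquad \mathcal D=\xi\cdot\nabla .$$
With $A_0=I-\xi\otimes\xi$, we have the identity
$$\mathcal Du=\nabla h\quad\Longrightarrow\quad(\mathcal D+1)(A_0:Du)=L_0h. \tag{2.5}$$

### 2.2. The shock conditions

Consider a shock with state (1) ahead. Let $\nu=(\cos\vartheta,\sin\vartheta)$ point into state (1), and put $\tau=\nu^\perp$ and $\kappa=\vartheta_\tau$. Define
$$H=(\xi-u_1)\cdot\nu,\qquad b=(\xi-u_1)\cdot\tau,\qquad R=|\xi-u_1|.$$
Then $H_\tau=\kappa b$ and $b_\tau=1-\kappa H$. The Rankine–Hugoniot conditions give, behind the shock,
$$h=h_s(H),\qquad u=u_1+\delta(H)\nu,\qquad U=-a\nu-b\tau,\qquad B=h_1+\tfrac12R^2-\ell(H), \tag{2.6}$$
where $a=H-\delta=H/\rho$ and $H^2=\rho(\rho^\gamma-1)/(\gamma(\rho-1))$. The entropy condition is $H>1$. These functions are smooth near $H=1$. Moreover $h_s'(1)=\delta'(1)=2/k$, $c^2-a^2=2(H-1)+O((H-1)^2)$, and $\ell'$ is comparable to $(H-1)^2$.

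Differentiating (2.6) along the shock gives $h_\tau=\kappa h_s'b$ and
$$\theta_\tau=q^{-2}\big(a+\kappa(\delta'b^2-a\delta)\big). \tag{2.7}$$
Hence, given (2.6), the equation $\theta_\tau=\Theta\cdot\tau$ is equivalent to
$$\nabla h=\kappa N,\qquad N=\frac{b^2(ah_s'+c^2\delta')-ac^2\delta}{c^2-a^2}\,\nu+h_s'b\,\tau . \tag{2.8}$$
Set $m=b^2/(c^2-a^2)$. The flow behind the shock is subsonic exactly when $m<1$. For $0<H-1\lesssim\varepsilon$ and bounded $m$,
$$kN=(4m-1+O(\varepsilon))\,\nu+(2+O(\varepsilon))\,b\,\tau . \tag{2.9}$$
In particular $N\ne0$, and $N$ is never a positive multiple of $\nu$. Finally, (2.1) gives $\omega=-\ell'b\kappa/a$ on the shock.

## 3. The von Neumann Criterion and Local Theory

Let $\vartheta_2$ be the normal angle of $S_2$, and let $H_2$ and $\delta_2$ be its values of $H$ and $\delta$. The curved shock must turn through the angle $\sigma:=\pi-\vartheta_2$.

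**Lemma 3.1.** *For small $\varepsilon$, state (2) exists and depends continuously on $\theta_w\in[\theta_c,\pi/2]$. The number $\bar\varepsilon:=c_2+\delta_2-1$ is comparable to $\varepsilon$, and $\sigma>0$ for $\theta_w<\pi/2$. State (2) is supersonic at $P_0$ exactly for $\theta_w>\theta_s$, and*
$$c_2-|P_0-u_2|\le0.03\,\bar\varepsilon .$$

*Proof.* Put $\psi=\vartheta_2-\theta_w$, and let $s_0=1+\varepsilon-k\varepsilon/2+O(\varepsilon^2)$ be the speed of the incident shock. The slip condition and the condition $P_0\in S_2$ read
$$\delta_2\sin\psi=\varepsilon\sin\theta_w,\qquad \cos\theta_w\big(H_2+\varepsilon\cos(\theta_w+\psi)\big)=s_0\cos\psi .$$
For $\theta_w$ bounded below, the implicit function theorem gives a root $\psi=\theta_w+O(\varepsilon)$, and state (2) is supersonic. The second equation shows $\psi<\pi/2$ when $\theta_w<\pi/2$, so $\sigma>0$.

For small $\theta_w$, put $\psi=\lambda\theta_w$. The system becomes
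$$\lambda(1-\lambda)=k\varepsilon/\theta_w^2+O(\theta_w^2),$$
with a smooth remainder. Since $k\varepsilon/\theta_w^2\le1/4.2$, the larger root is simple and satisfies $\lambda\ge0.609-o(1)$. Thus $\delta_2$ and $\bar\varepsilon=k\delta_2+O(\varepsilon^2)$ are comparable to $\varepsilon$.

At $P_0$, to leading order, $m=\lambda^2/(1-\lambda)$ and $c_2-|P_0-u_2|=(1-m)\bar\varepsilon/2$. So $m=1$ at $\lambda=(\sqrt5-1)/2$, which gives $\theta_s$, and $m\ge0.949-o(1)$ throughout. ∎

## 4. Reformulation of the Shock Reflection Problem

We choose small constants $M_0$ and $d_0$ depending on $\gamma$, then $r_0\le r_*$, and then $\varepsilon_0$. The notation $\lesssim$, $\approx$, $O(\cdot)$ allows constants depending on $(\gamma,M_0,d_0,r_0)$, but not on $\varepsilon$ or $\theta_w$. In $O(d_0)$ the constant depends only on $\gamma$. Two further parameters are chosen last: $\iota>0$, and then $\eta>0$.

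### 4.1. Coordinates near the sonic circles

The ray from $u_2$ in the direction $\vartheta_2$ divides $\Lambda$ into a *wedge side* and an *axis side*. For $r\ge r_0/4$, define
$$\varrho=|\xi-u_2|+\delta_2\ \text{ on the wedge side},\qquad \varrho=|\xi-u_1|\ \text{ on the axis side}.$$
Then $\varrho\in C^{1,1}$, $|\nabla\varrho|=1$, and $\nabla\varrho$ is tangent to both walls. Put
$$z=\varrho-1,\qquad x=\bar\varepsilon-z,\qquad v=\bar\varepsilon\,\frac{h-h_1}{h_2-h_1}.$$
The sonic arc of state (2) lies on $\{x=0\}$, and $v=(k+O(\varepsilon))(h-h_1)$.

Let $\theta_*$ be the angle of $-\nabla\varrho$. Let $B_*=kh_1+\lambda_*(\varrho^2-1)/2$, where $\lambda_*=1+O(\varepsilon)$ is chosen so that $B_*=kh_2$ at $x=0$. Then
$$2kh-2B_*=\lambda_*\big((2+\bar\varepsilon)(v-z)+zx\big). \tag{4.1}$$

### 4.2. Approximate domains

Set $x_\eta=\max(0,c_2-|P_0-u_2|)+\eta\le\bar\varepsilon/32$ and $y=x-x_\eta$. We replace the sonic arc by the arc $\Gamma_{arc}\subset\{y=0\}$ joining the wedge to $S_2$. Until §8, $P_1$ denotes its endpoint on $S_2$, and $\Gamma_{shock}$ starts there, tangentially to $S_2$.

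Where $\varrho_\tau\ne0$, write $N=\lambda\nabla\varrho+\mu\nu$. We modify $N$ near $P_1$, so that it is normal to $\Gamma_{arc}$ at that point:
$$N^\eta=N-(1-\chi)\mu\nu,\qquad \chi=\min\Big\{1,\sqrt{\frac{x_\eta}\varepsilon}\,\frac{y}{(y_0-y)_+}\Big\}.$$
Here $y_0=\sqrt{x_\eta}\min(\sqrt{x_\eta},|\Gamma_{arc}|)\lesssim\eta$. Thus $N^\eta\cdot\tau=N\cdot\tau$, and $N^\eta=N$ for $y\ge y_0$.

### 4.3. The matching operator

We construct an outer flow for $r>r_0/2$, and an inner flow in $S=\Lambda\cap B_{r_0}$. They will be made to agree on the circle $r=r_0/2$.

Let $\|g\|$ be the norm of the space of traces on this circle of $W^{2,4}$ functions satisfying the Neumann condition on the walls. Given such a $g$, solve
$$A_0:D^2\Phi=0\ \text{ for }\tfrac{r_0}2<r<r_0,\qquad \Phi=0\ \text{ on }r=r_0,\qquad \mathcal D\Phi-\Phi=g\ \text{ on }r=\tfrac{r_0}2,$$
with the Neumann condition on the walls. The Robin condition has the coercive sign, and even reflection removes the corners. Hence $\|\Phi\|_{W^{3,4}}\lesssim\|g\|$.

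Extend $\Phi=\Phi[g]$ inward, linearly and boundedly, so that it vanishes for $r\le r_0/4$. Set $\mathcal H[g]=\mathcal D\Phi-\Phi$. By (2.5), $L_0\mathcal H[g]$ vanishes for $r>r_0/2$, and we extend it by zero beyond $r_0$.

## 5. Iteration Scheme

Fix the wedge angle. We use a homotopy with two stages. In the first, the angle decreases from $\pi/2$ to the given value, while a coupling parameter $t$ equals $0$. In the second, $t$ increases to $1$. The inner sector $S$ always has the given angle.

### 5.1. Iteration set

The unknowns are as follows.

* The normal angle $\vartheta\in C^1[0,1]$ of $\Gamma_{shock}$, as a function of normalized arclength, with $\vartheta(0)=\vartheta_2$ and $\vartheta(1)=\pi$. The length is chosen so that the curve ends on the axis. This determines $\Omega$.
* A complex function $G\in C(\overline\Omega)$. Identifying $\mathbb R^2$ with $\mathbb C$, put
$$f=K(-\xi)^{\alpha-1}e^G,\qquad \alpha=\frac\pi{\pi-\theta_w},$$
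where $K\ge0$ is fixed by $\int_{\Gamma_{shock}}|f|/|N^\eta|=\sigma$. We write $\nabla h$ for $\bar f$, and define $h$ by integrating along rays from $P_3$, with $h(P_1)=h_2$.
* Functions $B-B_*$ and $\theta-\theta_*$ of class $C^1$ on $\Omega_1=\Omega\cap\{r>r_0/2\}$, the second vanishing on the walls. With $h$, they define $q,M,e,n,A$.
* The inner flow $(u^i,B^i)\in W^{1,p}(S)$, with $u^i\cdot\nu=0$ on the walls. Here $p=2+\theta_w/\pi$ for the given angle.
* A matching function $g$.

Domains are identified with fixed ones by stretching in $r$ and $\varphi$. On $\Omega_1$ we use coordinates $(\varsigma,\varphi)$, where $\varsigma$ is affine in $r$, equal to $0$ on the outer boundary and to $1$ on $r=r_0/2$. Let $J$ denote mollification at scale $\eta^2$ in these coordinates, after even reflection. Quantities that must vanish on the walls are reflected oddly there.

Let $\mathbf m$ be the field on $S$ with $\operatorname{div}\mathbf m=-2\rho^i$ that has the same curl as $\rho^iU^i$, the same normal component on the walls, and the same tangential component on $r=r_0$. It exists by Lemma A.2.

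The open set $\mathcal U$ consists of the unknowns for which the length of the shock is defined and
$$1+\eta<H<1+\bar\varepsilon,\ \ m<1\ \text{ on }\Gamma_{shock};\qquad b<0,\ \ \varrho_\tau<0,\ \ \mu>0\ \text{ where }x\le\bar\varepsilon/20; \tag{5.1}$$
$$|h-h_1|<2\bar\varepsilon,\qquad |f|<\eta^{-1/2},\qquad M<1,\qquad \|(B-B_*,\theta-\theta_*)\|_{C^1}<\varepsilon^{1/4}; \tag{5.2}$$
$$h^i>0,\qquad M^i<M_0,\qquad \mathbf m\cdot e_r<-r_0/2\ \text{ on }r=r_0. \tag{5.3}$$
By (5.1), $|b|\lesssim\sqrt\varepsilon$. So the outer boundary is a graph $z=Z(\varphi)$, transversal to $e$.

### 5.2. The iteration map

*Step 1. Pressure and shock.* Put
$$\mathfrak a=\min_{r_0/4\le r\le r_0/2}|f|,\qquad s=\min(1,\mathfrak a/\|g\|),\qquad F=t\,L_0\mathcal H[sg]. \tag{5.4}$$
We call $s$ the matching cutoff. It ensures $\|F/f\|_{L^4}\lesssim1$; we put $F/f=0$ when $t=0$. We seek $\mathcal Lh=0$ for $r>r_0/2$, and $L_0h=F$ for $r<r_0/2$.

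Write this as $(I-\mathbf w\otimes\mathbf w):D^2h+\mathbf b\cdot\nabla h=F$, with $\mathbf w$ and $\mathbf b$ computed from the unknowns. Together with $\operatorname{curl}\nabla h=0$, it is the complex equation
$$(2-|\mathbf w|^2)f_{\bar\xi}-\operatorname{Re}(\mathbf w^2f_\xi)=F-\operatorname{Re}(\mathbf bf).$$
Substitute the formula for $f$, divide by $f$, and freeze $\bar f/f$ and $F/f$. This gives a linear Beltrami equation for $G$, with right side in $L^4$. It is elliptic because $|\mathbf w|<1$.

We prescribe $\operatorname{Im}G$ on $\partial\Omega$ by requiring $\nabla h$ to have these directions:

* $\nabla\varrho$ on $\Gamma_{arc}$, and $N^\eta$ on $\Gamma_{shock}$;
* $e_r$ on the wedge, and $-e_r$ on the axis.

On the shock we take $\arg N^\eta-\vartheta\in(-2\pi,0)$, which is possible by (2.9). At $P_2$ we have $b=0$, so $\arg N=0$. Consequently the datum is Lipschitz on all of $\partial\Omega$, and zero on the walls.

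This Dirichlet problem has a unique solution with $\operatorname{Re}G(P_1)=0$, lying in $W^{1,p'}$ for some $p'>2$; see [1]. This solution is the new $G$. The new $\vartheta$ is defined by $\vartheta_\tau=|f|/|N^\eta|$, using the new $G$ and renormalizing $K$.

*Step 2. Transport.* In $\Omega_1$, solve
$$B^\sharp_e=-q,\qquad \theta^\sharp_e=-h_n/q^2,$$
with the values of state (2) on $\Gamma_{arc}$ and the values (2.6) on $\Gamma_{shock}$. The new $(B-B_*,\theta-\theta_*)$ is $tJ(B^\sharp-B_*,\theta^\sharp-\theta_*)$.

*Step 3. Inner flow.* On $r=r_0$, set
$$B^{in}=h_1+\tfrac{r_0^2}2+tJ\big(B-h_1-\tfrac{r_0^2}2\big),\qquad u^{in}=tJ(U\cdot e_\varphi),\qquad j=-\partial_\tau B^{in}-u^{in}.$$
Let $T$ and $Y$ solve $\mathbf m\cdot\nabla w+\rho^iw=0$, with inflow data $1$ and $j/(\mathbf m\cdot e_r)$ respectively (Lemma A.3). Thus $-\log T$ is the time that a particle has spent in $S$.

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Define
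$$\hat\omega=\rho^iYT^{-2}\psi(T/\iota),\qquad \omega^i=\rho^iYT^{-2}\big(\psi(T/\iota)+(T/\iota)\psi'(T/\iota)\big).$$
Then $\operatorname{div}(\hat\omega\,\mathbf m/\rho^i)=-\omega^i$.

The new $B^i$ equals $B^{in}$ on $r=r_0$. It is determined by requiring $\nabla B^i+U^i+\hat\omega U^{i\perp}$ to be divergence free and tangent to the walls. The new $u^i$ solves
$$A^i:Du=-\frac{U^i\cdot(\nabla B^i+U^i)}{(c^i)^2},\qquad \operatorname{curl}u=\omega^i,\qquad u\cdot e_\varphi=u^{in}\ \text{ on }r=r_0, \tag{5.5}$$
with the new $B^i$ and the old $U^i$.

*Step 4. Matching.* The new $g$ is $tJ(sg+h^i-h)$, evaluated on $r=r_0/2$.

**Lemma 5.1.** *The iteration map is continuous and locally compact on $\mathcal U$. Its fixed point index at the start of the homotopy is $1$. At a fixed point,*
$$h=h_2\ \text{ on }\Gamma_{arc},\qquad \nabla h=\kappa N^\eta,\ \ h=h_s(H)\ \text{ on }\Gamma_{shock}, \tag{5.6}$$
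*and, in $S$,*
$$\operatorname{div}(\rho^iU^i)=-2\rho^i,\qquad \nabla B^i+U^i+\hat\omega U^{i\perp}=0,\qquad \operatorname{curl}U^i=\omega^i. \tag{5.7}$$

*Proof.* The new $G$ and $\vartheta_\tau$ are Hölder continuous, and the outputs of Steps 2 and 4 are mollified. By Lemma A.3, weak convergence of the inner unknowns implies strong convergence of $\hat\omega$ and $\omega^i$ in $L^p$. Hence the new $B^i$ and $u^i$ converge strongly in $W^{1,p}$. This proves continuity and compactness.

At a fixed point, (5.6) follows from the prescribed directions and $H_\tau=\kappa b$. The first equation in (5.5) is conservation of mass, so $\mathbf m=\rho^iU^i$. The field $\nabla B^i+U^i+\hat\omega U^{i\perp}$ is then curl free, and the definition of $j$ makes its tangential component vanish on $r=r_0$. It is also divergence free and tangent to the walls, so it is zero.

At the start, $\sigma=t=0$. The outputs for $\vartheta$, $B$, $\theta$ and $g$ are constant, and $\hat\omega=\omega^i=0$. Multiply the old $u^i$ in Step 3 by a parameter in $[0,1]$. Any inner fixed point is a gradient, so the right side of (5.5) vanishes and $u^i=0$. This deforms the inner map to a constant. The remaining map for $G$ is compact with bounded range, so the index is $1$. ∎

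## 6. Estimates near the Shock and the Sonic Arc

In this section we consider any fixed point with $\sigma>0$. Then $\kappa>0$, and $\nabla h\ne0$ except at $P_3$. The local scale is
$$d=Z-z+\min(Z,\bar\varepsilon-Z).$$
We have $d=x$ for $x\le\bar\varepsilon/2$, and $d\approx Z+|z|$ for $x\ge\bar\varepsilon/32$.

**Lemma 6.1.** *We have $0<v\le\bar\varepsilon$. Off $\Gamma_{arc}$, the only possible local extrema of $v$ are minima at shock points where $b=0$. On the shock,*
$$2z=(1+m+O(\varepsilon))v,\qquad |Z'|\lesssim\sqrt Z, \tag{6.1}$$
$$m\ge0.8\quad\Longrightarrow\quad k\lambda=2+O(\varepsilon),\quad k\mu=4m-3+O(\varepsilon)>0. \tag{6.2}$$
*The part of the shock where $x\le\bar\varepsilon/16$ is an initial segment, on which $m\ge0.8$ and $-b\approx\sqrt\varepsilon$. In $\Omega_1$,*
$$|B-B_*|\lesssim\varepsilon^{1/4}d,\qquad |\theta-\theta_*|\lesssim d. \tag{6.3}$$

*Proof.* On the walls, $\nabla h$ is tangential and nonzero. Near $P_3$, $h$ increases along the wedge and decreases along the axis. At an extremum on the shock we have $b=0$, hence $N\cdot\nu<0$. This proves the first two assertions, and shows $H\le H_2$.

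At $P_2$, and at every critical point of $R$ on the shock, $R=H\le H_2$. So $\{R>H_2\}$ is an initial segment on which $b<0$. It lies on the wedge side, because the convex shock stays behind $S_2$.

The wedge-side part of the shock has length $(1+o(1))|b(P_1)|$. Since $m<1$, we have $b^2\le(1+O(\varepsilon))(R-1)$, and integration gives $R-1\ge\bar\varepsilon/5$ on this part. There $z=R-1+O(\varepsilon^2)$ and $\varrho_\tau=b+O(\varepsilon^{3/2})$. On the axis side, $z=R-1$ and $\varrho_\tau=b/R$.

Now $R^2=H^2+b^2$ gives (6.1), and (2.9) gives (6.2). From $v\le\bar\varepsilon$ and (6.1) we get $m\ge1-2x/\bar\varepsilon-O(\varepsilon)$. This proves the assertion about the initial segment.

We claim that on the outer boundary
$$|B^\sharp-B_*|\lesssim\varepsilon d,\qquad |\theta^\sharp-\theta_*|\lesssim d. \tag{6.4}$$
On the arc, and on the shock for $x\ge\bar\varepsilon/16$, this is immediate from the formulas. On the initial segment, integrating from $P_1$ gives
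$$|B^\sharp-B_*|\lesssim\varepsilon x+\varepsilon^2(\bar\varepsilon-v).$$
The condition $m<1$ means $kh>B^\sharp$, so (4.1) yields $\bar\varepsilon-v\lesssim x$. Then $\vartheta-\vartheta_2=\int|dH|/|b|\lesssim x/\sqrt\varepsilon$, and hence $|\delta\nu-\delta_2\nu_2|\lesssim x$. This proves (6.4).

By (5.2), mollification changes these boundary values by $O(\eta^{3/2})$, whereas $d\gtrsim\eta$. The gradient bound in (5.2) now gives (6.3). ∎

**Lemma 6.2 (Ellipticity).** *For $z\ge-d_0$,*
$$v-z\gtrsim d,\qquad c^2-q^2=(2+O(d_0))(v-z).$$
*Also $v\ge\bar\varepsilon-2y$ for $x\le\bar\varepsilon/16$, and $c^2-a^2-b^2\gtrsim d$ on the shock.*

*Proof.* For $z\ge-d_0$, equation (2.3) takes the form
$$A:D^2v+2v_e+2v_e^2=O(d_0)(|\nabla v|+|\nabla v|^2)+O(v_n^2). \tag{6.5}$$
Consider a barrier $\underline v=\Psi(z)-\beta(\varphi-\varphi_0)^2$, and put $W=A\nabla\varrho\cdot\nabla\varrho$. By Bony's maximum principle and Hopf's lemma, $v-\underline v$ has no minimum in the interior, or on a wall, at a point where
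$$W\Psi''-\Psi'+2\Psi'^2-2\beta>O(d_0)(|\Psi'|+\Psi'^2+\beta). \tag{6.6}$$
If $\beta=0$ and $\Psi'>0$, it also has no minimum at a shock point other than $P_1$ where $m\ge0.8$. Indeed, at such a minimum $\nabla v-\Psi'\nabla\varrho$ would be a nonpositive multiple of $\nu$. This contradicts (5.6), since $\kappa\chi\mu>0$.

First take $\underline v=z+zx/(20\bar\varepsilon)$ on $\{z\ge0\}$. It lies below $v$ on $\{z=0\}$ and on $\Gamma_{arc}$. At a negative minimum on the shock, $v<1.05z$, so $m>0.8$ by (6.1). At any other negative minimum, (4.1) and (6.3) give $W\le\bar\varepsilon/30$, so (6.6) holds. Therefore
$$v-z\ge zx/(20\bar\varepsilon)\qquad\text{for }z\ge0. \tag{6.7}$$

Next fix $\varphi_0$ and put $Z_0=Z(\varphi_0)$. By (6.1), for a small constant $c_1$ the rectangle
$$-Z_0\le z\le Z_0/2,\qquad |\varphi-\varphi_0|\le c_1\sqrt{Z_0}$$
does not meet the outer boundary. Take
$$\underline v=z+\tfrac{c_1^2}{20}\big(\tfrac{Z_0}2-z\big)-\tfrac1{10}(\varphi-\varphi_0)^2 .$$
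It satisfies (6.6), and on the sides of the rectangle $\underline v\le\max(z,0)\le v$. Thus $v\ge\underline v$. Together with (6.7) and $v>0$, this gives $v-z\gtrsim d$. The two statements about the sound speed follow from (4.1), (6.3) and (6.4).

Finally take $\underline v=\bar\varepsilon-2y$ on $\{x\le\bar\varepsilon/16\}$. On $x=\bar\varepsilon/16$ we have $\underline v\le z\le v$, and the same comparison applies. ∎

**Proposition 6.3.** *We have $\kappa\lesssim1$, and $v\lesssim d$ for $x\ge\bar\varepsilon/20$. In $\Omega_1$, in the coordinates $(z,\varphi)$,*
$$\sqrt d\,|v_z|+|v_\varphi|\lesssim\mathfrak p:=\frac{\varepsilon}{\sqrt{\varepsilon+|z|}}. \tag{6.8}$$
*If $\sigma\le\varepsilon^{3/4}$, then also*
$$|h-h_2|\lesssim\sigma\sqrt\varepsilon,\qquad |\nabla h|\lesssim\min(1,\sigma\sqrt\varepsilon/x),\qquad \kappa\lesssim\sigma/\sqrt x\ \text{ where }\chi=1. \tag{6.9}$$

*Proof.* For $z\le-d_0$ the equation is uniformly elliptic, and standard estimates apply. So fix a point $\xi_0$ with $z\ge-d_0$.

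*Step 1. Rescaling.* We use a box centered at $\xi_0$, whose sides are a small constant times $\mathfrak r$ in $z$ and $\varpi$ in $\varphi$.

(a) If $x(\xi_0)\ge\bar\varepsilon/20$, take $\mathfrak r=(v+d)(\xi_0)$, $\varpi=\sqrt{\mathfrak r}$, and $V=v/\mathfrak r$.

(b) Otherwise, let $\varpi$ be the smaller of $\sqrt x$ and the length of the level arc of $z$ through $\xi_0$. Take $\mathfrak r=\varpi\sqrt x$ and $V=(v-\bar\varepsilon)/(y(\xi_0)+\mathfrak r)$. Then $\varpi\gtrsim\min(\sqrt x,y/\sqrt\varepsilon)$, and $|V|\lesssim1$ by Lemma 6.2.

Rescale the box to a unit square with coordinates $(X_1,X_2)$. By Lemma 6.1, the rescaled domain is uniformly Lipschitz. By (6.3), the form $A\nabla v\cdot\nabla v$ is comparable to $(c^2-q^2)v_z^2+v_\varphi^2$.

*Step 2. Continuity.* In case (a), on the set $\{V<2\}$, the rescaled form is comparable to $\mathsf wV_{X_1}^2+V_{X_2}^2$, where
$$V+|z|/\mathfrak r\lesssim\mathsf w\lesssim1 .$$
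The conormal flux is zero on the walls. On the shock it is $O(\mathfrak r\kappa)$. Since $b_\tau=1-\kappa H$ and $|b|\lesssim\sqrt{\mathfrak r}$ in the box, we have $\int\kappa\lesssim\sqrt{\mathfrak r}$ there. So the rescaled flux has bounded total mass.

Test (2.3) with $\zeta^2(\sqrt2-\sqrt V)_+$, where $\zeta$ is a cutoff. The quadratic term carries the small factor $\mathfrak r$ and is absorbed. The first-order term is absorbed by the Cauchy–Schwarz inequality, because $\mathsf w/\sqrt V\gtrsim\sqrt{\mathsf w}$ and $\int\mathsf w^{-1/2}\lesssim1$. We obtain
$$\int\zeta^2\,\big|\nabla\min(V,2)^{5/4}\big|^2\lesssim1 .$$

In case (b), the rescaled equation is uniformly elliptic. The flux $A\nabla v\cdot\nu$ on the shock is nonnegative, since $\lambda$, $\chi\mu$ and $A\nabla\varrho\cdot\nu$ are. Testing with $\zeta^2V$, which is nonpositive and vanishes on $\Gamma_{arc}$, gives $\int\zeta^2|\nabla V|^2\lesssim1$.

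Flatten the boundary. By the Courant–Lebesgue lemma, every point is surrounded by small arcs on which $\min(V,2)$ has small oscillation. By Lemma 6.1, the values inside such an arc are controlled by those on it, except possibly for a minimum at a shock point with $b=0$. At such a point $H=R$. Everywhere else on the shock $H\le R$, and $(R-1)/\mathfrak r$ is uniformly Lipschitz in the rescaled box. Hence this minimum lies below the value at the end of the arc by at most a constant times the radius.

Thus $\min(V,2)$ has a uniform modulus of continuity. In case (a), suppose $v(\xi_0)\gg d(\xi_0)$. The boundary point with the same $\varphi$ is then close to $\xi_0$ in the rescaled box, and $v\lesssim Z\lesssim d$ there. This contradicts continuity. So $v\lesssim d$, and after shrinking the box the equation is uniformly elliptic in both cases.

*Step 3. Gradient.* We check the boundary hypothesis of Lemma A.1. On the walls and on $\Gamma_{arc}$, $V_{X_2}=0$.

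On the shock, in case (a), (2.9) gives
$$\nabla V\ \propto\ \kappa\Big[\big(4m-1,\ (3-4m)\,b/\sqrt{\mathfrak r}\big)+O(\sqrt\varepsilon)\Big].$$
The vector in brackets has length $\approx1$, so $\kappa\approx|\nabla V|$. Its derivative along the rescaled shock is $O(1+\kappa)$, by the formulas for $H_\tau$ and $b_\tau$.

In case (b), $v_z\approx\kappa$ and $v_\varphi\approx\kappa\chi\sqrt\varepsilon$. The cotangent of the angle of $\nabla V$ is
$$\sqrt x\,\frac{v_z}{v_\varphi}=\sqrt x\;\frac{\lambda/\chi+\mu\,\nu\cdot\partial_z\xi}{\mu\,\nu\cdot\partial_\varphi\xi},\qquad \nu\cdot\partial_\varphi\xi\approx\sqrt\varepsilon .$$
The definition of $\chi$ makes this angle a Lipschitz function of $y/y_0$, vanishing at $P_1$. Boxes that meet $\{\chi<1\}$ have $\mathfrak r\approx y_0$. The other factors have logarithmic derivatives $O(1+|\nabla V|)$ along the rescaled shock.

Lemma A.1 now gives $|\nabla V|\lesssim\operatorname{osc}V$. In case (a), this yields $\kappa\lesssim1$ and (6.8), since $\operatorname{osc}v\le\bar\varepsilon$. In case (b), it yields
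$$|v_z|\lesssim1+y/\mathfrak r\lesssim\sqrt{\varepsilon/x},\qquad |v_\varphi|\lesssim\sqrt\varepsilon. \tag{6.10}$$
The second bound gives $\kappa\lesssim1$ where $\chi=1$. The first gives it where $\chi<1$, since $y\lesssim\mathfrak r$ there.

Finally, $\operatorname{osc}v\lesssim\int|b|\kappa\lesssim\sigma\sqrt\varepsilon$. If $\sigma\le\varepsilon^{3/4}$, then $d\approx x$ and $\varpi\approx\sqrt x$ everywhere, and the same estimate gives (6.9). ∎

**Lemma 6.4.** *The functions $B^\sharp-B_*$, $\theta^\sharp-\theta_*$, $B-B_*$ and $\theta-\theta_*$, and their $\varphi$-derivatives at fixed $\varsigma$, are $O(\varepsilon)$. Their $\varsigma$-derivatives are $O(\mathfrak p)$.*

*Proof.* By (6.3) and (6.8),
$$|h_n|\lesssim\mathfrak p,\qquad (1-M^2)|h_e|\lesssim\varepsilon,\qquad \int\mathfrak p\,d\varsigma\lesssim\varepsilon .$$
The transport equations, (6.4) and Gronwall's inequality bound the four functions by $O(\varepsilon)$. They also give $B_e^\sharp-B_{*e}=O(\varepsilon)$ and $\theta^\sharp_e-\theta_{*e}=O(\mathfrak p)$.

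Put $E=\theta^\sharp_n-\Theta\cdot n$, so that $\nabla\theta^\sharp=\Theta+En$. Take the curl of this identity and of $\nabla B^\sharp=-qe+B_n^\sharp n$. Using (2.4), we get
$$\operatorname{div}(Ee)=\frac{\theta_n-\Theta\cdot n}q+O(|B_e+q|),\qquad \operatorname{div}(B^\sharp_ne)=q\theta_e-\frac{B_n-h_n}q. \tag{6.11}$$
On the outer boundary, $E$ and $B_n^\sharp$ are $O(\varepsilon)$. This follows from (2.6), (2.7), $\kappa\lesssim1$ and $|e\cdot\tau|\lesssim\sqrt\varepsilon$.

Up to a factor $\approx1$, we have $\partial_n=\pm\partial_\varphi+O(\sqrt\varepsilon)\partial_\varsigma$, and $\sqrt\varepsilon\,\mathfrak p\le\varepsilon$. Let $\mathfrak m(\varsigma)$ be the supremum of $|\partial_\varphi(B^\sharp-B_*)|+|\partial_\varphi(\theta^\sharp-\theta_*)|$ over smaller values of $\varsigma$. Integrating (6.11) along $e$ gives
$$\mathfrak m(\varsigma)\lesssim\varepsilon+\int_0^\varsigma\mathfrak m(\varsigma'+\eta^2)\,d\varsigma' .$$
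Using an exponential weight, we conclude $\mathfrak m\lesssim\varepsilon$. Mollification preserves all these bounds. ∎

**Lemma 6.5.** *On the shock, $H-1\ge c(\varepsilon)>0$, independently of $\eta$.*

*Proof.* Lemma 6.2 gives $v\gtrsim\varepsilon$ at the point of the wedge where $z=0$. Apply Harnack's inequality along the wedge, and then along $\{z=-d_0\}$. We get $v\ge c'(\varepsilon)>0$ on that curve.

Take $\underline v=c'|z|^{3/4}$ on $\{-d_0\le z\le0\}$. At a negative minimum of $v-\underline v$ we have $W\le(2+O(d_0))(\underline v+|z|)$, and (6.6) holds. Thus $v\ge c'|z|^{3/4}$.

On rays ending at shock points with $Z\le\bar\varepsilon/2$, we also have $v\lesssim Z+|z|$. Taking $z=-Z$ gives $Z\gtrsim c'^4$. ∎

## 7. Estimates near the Wedge Vertex

We now consider the inner flow at a fixed point, and drop the superscript $i$. By Lemma 6.4, $j=O(\varepsilon)$, so $|\omega|+|\hat\omega|\lesssim\varepsilon\rho/T$.

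By (5.7), $B$ is Lipschitz and $U\cdot\nabla B=-q^2$. Hence $A:Du=0$. Also, every component of a set $\{B>\beta\}$ reaches the arc $r=r_0$; otherwise, testing the mass equation with $(B-\beta)_+$ on that component gives a contradiction. In particular, $B\le h_1+O(r_0^2)$.

Lemma A.3 gives, for $\Psi=\Psi(T,Y,B)$,
$$\operatorname{div}(\rho U\Psi)=-\rho\,(2\Psi+T\Psi_T+Y\Psi_Y+q^2\Psi_B). \tag{7.1}$$

**Lemma 7.1.** *Put $w=U/\sqrt B$ and $\mathfrak n=r_0+C\varepsilon/\theta_w$. Then*
$$\int_{\{T\le\iota\}}\rho\lesssim\iota^2,\qquad \|\omega\|_{L^{7/4}}\lesssim\|j\|_{L^{7/4}},\qquad \|u\|_{W^{1,7/4}}\lesssim\varepsilon, \tag{7.2}$$
$$\|B^{-1/2}\|_{L^2}+\Big\|\frac{|\omega|+|\hat\omega|}{\sqrt B}+|\nabla\log B|+|Dw|\Big\|_{L^{2,\infty}}\le C'\mathfrak n, \tag{7.3}$$
*where $C'$ is independent of $r_0$. Moreover $B\ge c(\iota)>0$.*

*Proof.* Let $\rho_B=((\gamma-1)B)^{1/(\gamma-1)}$, which is comparable to $\rho$. Integrate (7.1) with each of the functions
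$$\min(T^{-2},\iota^{-2}),\qquad \big(|Y|T^{-2}\psi(2T/\iota)\big)^{7/4},\qquad B^{-\gamma/(\gamma-1)},\qquad \min(T^{-2},\lambda^2/\rho_B).$$
Since $M<M_0$, the right side is nonpositive each time. The first two choices give the first two bounds in (7.2), and Lemma A.2 gives the third. The last two choices give
$$\int B^{-1}\lesssim r_0^2,\qquad \big|\{\sqrt{\rho_B}/T>\lambda\}\big|\lesssim\lambda^{-2}.$$
Because $\gamma\le2$, we have $\rho/\sqrt B\lesssim\sqrt{\rho_B}$. Hence $\|(|\omega|+|\hat\omega|)/\sqrt B\|_{L^{2,\infty}}\lesssim\varepsilon$. This is the only place where $\gamma\le2$ is essential.

By (5.7), the quantities $|\nabla\log B|$, $|A:Dw|$ and $|\operatorname{curl}w|$ are all $O((1+|\omega|+|\hat\omega|)/\sqrt B)$. Apply Lemma A.2 separately to the $L^2$ part and the $L^{2,\infty}$ part of the data. This gives (7.3).

Finally, $|\nabla\sqrt B|\le C(\iota)$. Since $1/B$ is integrable with a uniform bound, $B$ is bounded below. ∎

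**Lemma 7.2.** *For $r\ge r_0/4$,*
$$T\gtrsim1,\qquad |u|+|\omega|+|h-h_1|\lesssim\varepsilon .$$

*Proof.* By Fubini's theorem, choose $r_1\in(r_0/8,r_0/4)$ such that $u=O(\varepsilon)$ in $W^{1,3/2}$ of the circle $r=r_1$. The gas leaves $\mathbb A=\{r_1<r<r_0\}$ through this circle. Put $T_0=r_1/(2r_0)$, and
$$\mathcal E=\mathbb A\cap\{T<r/r_0-T_0\},\qquad \mathcal M=\int_{\mathcal E}\rho .$$
The function $\Psi=(r/r_0-T_0-T)_+$ vanishes on $r=r_0$. On $\mathcal E$ it satisfies $U\cdot\nabla\Psi\le|u|/r_0-T_0$. Integrating $\operatorname{div}(\rho U\Psi)$ over $\mathbb A$ gives
$$\mathcal M\lesssim\int_{\mathcal E}\rho|u| .$$

Next use (7.1) with truncations of $T^{-3/2}$, cut off for $T\ge T_0$. Since $\mathbb A\cap\{T<T_0\}\subset\mathcal E$, this gives $\int_{\mathcal E}\rho T^{-3/2}\lesssim\mathcal M$. Thus $\|\omega\|_{L^{3/2}(\mathcal E)}\lesssim\varepsilon\mathcal M^{2/3}$. Outside $\mathcal E$ we have $|\omega|\lesssim\varepsilon$.

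The div–curl estimates in $\mathbb A$ therefore give $u=u'+u''$, with $|u'|\lesssim\varepsilon$ and $\|u''\|_{L^6}\lesssim\varepsilon\mathcal M^{2/3}$. Hence
$$\mathcal M\lesssim\varepsilon\mathcal M+\varepsilon\mathcal M^{3/2},$$
which forces $\mathcal M=0$. The bounds for $T$, $\omega$ and $u$ follow, and (5.7) gives the bound for $h$. ∎

**Proposition 7.3.** *We have $M\le M_0/2$ in $S$.*

*Proof.* In this proof, constants are independent of $r_0$. Suppose $M(\xi_0)>M_0/2$. Put $h_0=h(\xi_0)$ and $\beta=(\gamma-1)M_0^2/32$, so that $B(\xi_0)>(1+4\beta)h_0$.

Let $\mathcal G$ be the component of $\{h<(1+\beta)h_0\}$ containing $\xi_0$. By Lemma 7.2 and the upper bound for $B$, both $\mathcal G$ and $\{B<(1+3\beta)h_0\}$ lie in $\{r<r_0/4\}$.

*Step 1. There is a point $\xi_*\in\mathcal G$ with $B(\xi_*)<(1+2\beta)h_0$.* Otherwise $q^2\approx h\approx h_0$ in $\mathcal G$. As in (2.2), equations (5.7) show that
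$$\frac{A\nabla h}{q^2}-\frac eq-\frac{\omega-\hat\omega}{q}\,n$$
is a rotation of $\nabla\theta$. So it is divergence free in $\mathcal G$ and tangent to the walls.

The function $\omega-\hat\omega$ is $O(\varepsilon\rho/\iota)$ and is supported in $\{T\le\iota\}$. By Lemma 7.1, $\|1+|\omega-\hat\omega|\|_{L^{2,1}(\mathcal G)}\lesssim\mathfrak n\sqrt{h_0}$.

Extend the coefficients $h_0A/q^2$ by the identity, and the source by zero. Solve the resulting divergence-form equation in $S$, with zero data on $r=r_0$ and the conormal condition on the walls. By Meyers' estimate and interpolation, the solution is $O(\mathfrak nh_0)$ in $L^\infty$. The maximum principle in $\mathcal G$ then gives
$$h\ge(1+\beta-C\mathfrak n)h_0 .$$
For small $\mathfrak n$, this fails at $\xi_0$.

*Step 2. A sublevel set with a slow boundary.* Let $\mathcal K(l)$ be the component of $\{B<l\}$ containing $\xi_*$. Consider levels
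$$(1+2\beta)h_0<l_1<l_2<(1+3\beta)h_0 .$$
We have $\operatorname{div}(|\hat\omega|U)=-|\omega|$ and $\operatorname{div}(\rho U)=-2\rho$. Test both equations with $\min\{1,(l_2-B)/(l_2-l_1)\}$ on $\mathcal K(l_2)$. Since $q|\nabla B|\le q^2(1+|\hat\omega|)$, we obtain
$$\frac1{l_2-l_1}\int_{\mathcal K(l_2)\cap\{B>l_1\}}q\,|\nabla B|\lesssim\int_{\mathcal K(l_2)}(1+|\omega|)\lesssim\mathfrak n\sqrt{h_0}\,\operatorname{diam}\mathcal K(l_2).$$
Choose $l_1$ and $l_2$ close to a point of continuity of the monotone function $\operatorname{diam}\mathcal K(l)$. The coarea formula gives a level $l$ for which $\mathcal K=\mathcal K(l)$ and $D=\operatorname{diam}\mathcal K$ satisfy
$$\int_{\partial\mathcal K\cap S}q\,d\mathcal H^1\lesssim\mathfrak n\sqrt{h_0}\,D. \tag{7.4}$$

*Step 3. Contradiction.* Join $\xi_*$ to $\xi_0$ within $\mathcal G$. Then join $\xi_0$ to the arc $r=r_0$ within $\{B>(1+4\beta)h_0\}$. At every point of this path,
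$$h<(1+\beta)h_0\quad\text{or}\quad B>(1+4\beta)h_0. \tag{7.5}$$
Let $\xi_1$ be its last point in $\overline{\mathcal K}$. Stretch the angle so that $S$ becomes a half-disc, in which circles about $\xi_1$ of radius less than $cD$ cut out connected arcs. Each such arc meets both $\mathcal K$ and the part of the path outside $\mathcal K$. So it meets $\partial\mathcal K$.

By (7.3), on most of these arcs the oscillations of $w$ and $\log B$ are $O(\mathfrak n)$. By (7.4), on most of them $|w|\lesssim\mathfrak n$ at every point of $\partial\mathcal K$. On an arc with both properties,
$$B=l(1+O(\mathfrak n)),\qquad h=l(1+O(\mathfrak n))$$
everywhere. This contradicts (7.5) when $\mathfrak n\ll\beta$. Since $\theta_w\gtrsim\sqrt\varepsilon$, this smallness holds once $r_0$, and then $\varepsilon_0$, are small. ∎

## 8. Existence of a Fixed Point and Removal of the Matching Cutoff

### 8.1. The fixed point and the limit $\eta\to0$

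For small $\eta$, the results of §6 and §7 show that every fixed point satisfies (5.1)–(5.3) with a uniform margin. For $\sigma=0$ this is explicit. The length of the shock is bounded, and $s\|g\|\le\mathfrak a\lesssim\varepsilon$. The Beltrami equations for $G$ are uniformly elliptic, with bounded data, for fixed $\eta$. Also $(u^i,B^i)$ is bounded in $W^{1,p}$ for fixed $\iota$.

Hence the set of fixed points along the homotopy is compact in $\mathcal U$. By Lemma 5.1 and homotopy invariance of the index [17], there is a fixed point at $t=1$.

Let $\eta\to0$ along a subsequence. The shocks converge in $C^1$ to a convex $C^{1,1}$ curve. The functions $h,B,\theta,u^i,B^i$ converge uniformly, and $\nabla h$ converges locally uniformly. In the limit $B=B^\sharp$ and $\theta=\theta^\sharp$. Thus $B_e=-q$, and (6.11) becomes
$$\operatorname{div}(Ee)=E/q .$$

The inflow value of $E$ is zero, for the following reasons.

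* On the part of the shock where $\chi=1$, $E\to0$ by the equivalence (2.8).
* On the rest of the shock, $E$ is bounded and the length tends to zero.
* On $\Gamma_{arc}$, either $x_\eta\to0$ and $E\to0$ by (6.10), or the length tends to zero.

Since $e$ is Lipschitz, $E=0$. So the outer flow $(h^o,u^o)$ satisfies (2.2) in $\Omega_1$, together with the shock conditions (2.6) and the slip condition. It equals state (2) on $P_1P_4$, and $u^o=O(\varepsilon)$.

The inner limit satisfies (5.7), with the same $B$ and $u\cdot e_\varphi$ as the outer flow on $r=r_0$. We continue to write $\mathfrak a$ for the limit of (5.4).

### 8.2. The size of the diffracted wave

We compare the outer flow with a reference flow $(\bar\rho,\bar u)$. If $\sigma\ge\pi/4$, this is the incident shock alone. If $\sigma<\pi/4$, it is the two-shock flow with $S_2$ continued to the axis.

Each reference flow is an exact solution, except that it violates the slip condition on one segment $P_3P$ of a wall. Put $\mathfrak s=|P|\,|\bar\rho\bar u\cdot\nu|$ on this segment. In the two cases, $\mathfrak s\approx\varepsilon\theta_w$ and $\mathfrak s\approx\varepsilon\sigma$ respectively.

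Let $\|\omega\|$ be the supremum of the $L^{7/4}$ norms of the outer vorticity on the circles $r_0/2\le r\le r_0$. Below, $o(\cdot)$ refers to $\varepsilon\to0$, uniformly in $\theta_w$ and $\iota$.

**Lemma 8.1.** *We have $\mathfrak a\gtrsim\mathfrak s$ and $\|\omega\|=o(\mathfrak a)$. Also $\|\nabla h^o\|_{W^{1,4}(r_0/8<r<r_0)}\lesssim\mathfrak a$.*

*Proof. Step 1. Small terms.* We claim that
$$\|\omega\|+\int_{\{r>r_0/2\}}|\rho u\otimes u-\bar\rho\bar u\otimes\bar u|=o(\mathfrak s). \tag{8.1}$$
The vorticity is $O(\varepsilon^{5/2}\kappa)$ on the shock and zero on the sonic arc. It is transported by $\operatorname{div}(\omega U)=-\omega$. If $\sigma\ge\varepsilon^{3/4}$, the left side of (8.1) is $O(\varepsilon^2)$, while $\mathfrak s\gtrsim\varepsilon^{7/4}$.

If $\sigma<\varepsilon^{3/4}$, then (6.9) gives $\|\omega\|\lesssim\varepsilon^2\sigma$. Integrating $qu_e=-\nabla h$ along streamlines gives
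$$|u|\lesssim\sigma\sqrt\varepsilon\,|\log(\sigma\sqrt\varepsilon)|\qquad\text{in }\Omega_1 .$$
The region between the shock and $S_2$ has area $O(\sigma)$. So (8.1) holds in this case too.

*Step 2. A weak equation.* The function $h'=h^o-\bar h$ has one sign, by Lemma 6.1. Let $\zeta$ be smooth and satisfy the Neumann condition on the walls. Split $\zeta$ by a radial cutoff.

For the part supported in $\{r>r_0/2\}$, test the mass equation with $(\mathcal D+1)\zeta$ and the momentum equation with $\nabla\zeta$. Subtract the same identities for the reference flow. For the part supported in $\{r<r_0\}$, use $L_0h^o=F+O(\varepsilon)(|D^2h^o|+|\nabla h^o|)$ and interior estimates. With $L_0^*=\Delta-(\mathcal D+2)(\mathcal D+1)$, we obtain
$$-\int|h'|\,L_0^*\zeta=\mathfrak s\,\zeta(P)+O(\mathfrak a+\varepsilon\|h'\|_{L^1})+o(\mathfrak s). \tag{8.2}$$
Taking $\zeta=1$ gives $\|h'\|_{L^1}\lesssim\mathfrak s+\mathfrak a$. By interior estimates and (8.1), it remains only to prove $\mathfrak a\gtrsim\mathfrak s$.

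*Step 3.* Suppose $\mathfrak a/\mathfrak s\to0$ along a sequence with $\varepsilon\to0$. A subsequence of $|h'|/\mathfrak s$ converges to a measure $\mathsf m\ge0$.

In $\{r<1\}$ the convergence is locally uniform, and it is in $C^1$ away from the vertex. The limit solves $L_0=0$ and has a critical point in the annulus of (5.4). It is also a limit of functions without critical points there. After even reflection, a critical point of a nonconstant solution is isolated and has nonzero index. So the limit is a constant.

Consider an open arc of the unit circle, away from $P$, outside which $\mathsf m$ has constant density. In (8.2), take
$$\zeta=(r-1)\,\zeta_0(\varphi)\,\zeta_1\big((r-1)/\beta\big),$$
with cutoffs $\zeta_0$ and $\zeta_1$, and let $\beta\to0$. On the circle $L_0^*\zeta=-3\zeta_0$, so $\mathsf m$ does not charge the arc. For general $\zeta$ supported near the arc, $\int_{r<1}L_0^*\zeta=-\int_{r=1}\zeta$. Hence the densities on the two sides are equal.

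If $\lim\sigma\in(0,\pi)$, the limits of the sonic arc and of the shock are two such arcs. Their outer densities differ, which is a contradiction.

If $\lim\sigma\in\{0,\pi\}$, then $|P|\to1$, and $\mathsf m$ vanishes for $r>1$. So the interior constant is zero, and $\mathsf m$ is supported in $\{r=1\}$. The choices $\zeta=1$ and $\zeta=r^2$ give $2\int\mathsf m=1$ and $8\int\mathsf m=1$, again a contradiction. ∎

### 8.3. Removal of the cutoff

**Proposition 8.2.** *We have $h^i=h^o$ on $r=r_0/2$.*

*Proof.* Let $\bar g$ be the weak limit of $sg$ as $\eta\to0$, so that $\|\bar g\|\le\mathfrak a$. Put
$$\tilde h=h^o-\mathcal H[\bar g].$$
Then $L_0\tilde h=0$ for $r<r_0/2$.

Define $\tilde u=u^o-\nabla\Phi[\bar g]$ for $r\ge r_0/2$, and extend it inward by solving $\mathcal D\tilde u=\nabla\tilde h$. By (2.2) and Lemma 8.1, $|Du^o|\lesssim\mathfrak a+|\omega|$ in the annulus $r_0/2<r<r_0$. Hardy's inequality along rays, valid for exponents below $2$, then gives $\|D\tilde u\|_{L^{7/4}(S)}\lesssim\mathfrak a$.

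In the annulus, $A_0:D\tilde u=O(\varepsilon)|Du^o|$ and $\operatorname{curl}\tilde u=\omega$. Inside it, both quantities are homogeneous of degree $-1$, by (2.5). Hence
$$\|A_0:D\tilde u\|_{L^{7/4}(S)}+\|\operatorname{curl}\tilde u\|_{L^{7/4}(S)}\lesssim\varepsilon\mathfrak a+\|\omega\|=o(\mathfrak a).$$

For the inner flow, $A^i:Du^i=0$. Lemma 7.1 gives $\|\omega^i\|_{L^{7/4}}\lesssim\|\omega\|$ and, with Sobolev's inequality, $\|A^i-A_0\|_{L^{14}}\lesssim\varepsilon$. The fields $u^i$ and $\tilde u$ have the same boundary data. Lemma A.2 therefore gives
$$\|u^i-\tilde u\|_{W^{1,3/2}(S)}=o(\mathfrak a).$$

For $r\ge r_0/4$, the momentum equations give
$$\nabla(h^i-\tilde h)=\mathcal D(u^i-\tilde u)+O(\varepsilon)\big(|Du^i|+|Du^o|\mathbf 1_{\{r>r_0/2\}}\big).$$
On $r=r_0$, equality of the Bernoulli functions gives $h^i-\tilde h=\xi\cdot(u^i-\tilde u)+O(\varepsilon)|u^i-u^o|$. Thus $\|h^i-\tilde h\|_{L^1(r_0/4<r<r_0)}=o(\mathfrak a)$.

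Now return to $\eta>0$. By Step 4 of the iteration, $g$ is the mollified trace of $h^i-h+\mathcal H[sg]$. By Lemma 7.2, $h^i$ solves (2.3) in the annulus, with coefficients within $O(\varepsilon)$ of those of $L_0$. So $L_0(h^i-h+\mathcal H[sg])$ is bounded by $C\varepsilon$ times the first and second derivatives of $h^i$ and $h$. Interior $W^{2,4}$ estimates and the preceding $L^1$ bound give
$$\limsup_{\eta\to0}\|g\|\le C\varepsilon\mathfrak a+o(\mathfrak a)<\mathfrak a .$$
Therefore $s=1$ for small $\eta$, and $g=J(g+h^i-h)$. Letting $\eta\to0$ proves the proposition. ∎

## 9. Proof of Main Theorem

We first show that the inner and outer flows coincide for $r_0/2<r<r_0$. Let primes denote differences, inner minus outer. The relative energy
$$\mathcal E=\tfrac12\rho^i|u'|^2+\rho^ih'-p'$$
is comparable to $|u'|^2+h'^2$. Since $|Du^o|\lesssim\varepsilon$ in this annulus, the relative energy identity [11] reads
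$$\operatorname{div}(\mathcal EU^i+p'u')+2\mathcal E=O(\varepsilon)\mathcal E .$$

The flux through the walls is zero. On $r=r_0/2$ we have $p'=0$ by Proposition 8.2, and the gas leaves the annulus. So the outward flux there is nonnegative.

On $r=r_0$ we have $u'\cdot e_\varphi=0$ and $B'=0$. Hence $h'=(r_0+O(\varepsilon))\,u'\cdot e_r$, and the outward flux is
$$\tfrac12r_0\big(1-r_0^2+O(\varepsilon)\big)(u'\cdot e_r)^2\ge0 .$$
Integration gives $\mathcal E=0$. The two flows thus define a single flow in $\Omega$.

By (5.7), this flow solves (1.2) except for the force $\rho(\omega^i-\hat\omega)U^\perp$. By (7.2), the $L^1$ norm of this force is $O(\varepsilon\iota)$.

Let $\iota\to0$. The outer estimates are independent of $\iota$. In $S$, the functions $U$ and $B$ are bounded, and their gradients are bounded in $L^{2,\infty}$, by Lemma 7.1. So a subsequence converges strongly, and the limit solves (1.2) with the slip condition. It satisfies $|U|\le M_0c/2$ in $S$, by Proposition 7.3. It has $\rho>0$ almost everywhere, because $\int_SB^{-1}$ is bounded.

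The limit is bounded and lies in $W^{1,s}(\Omega)$ for $s<2$, so the chain rule gives conservation of energy in $\Omega$. Extend it by states (0), (1) and (2). The conditions (2.6) hold on the reflected shock, with $H>1$ by Lemma 6.5. We have obtained an entropy solution of Problem 2 with properties 1 and 3.

Continuity and strict subsonicity in property 2 follow from Lemma 6.2, Proposition 6.3 and Lemma 6.4. The first bound in (6.10) gives Lipschitz continuity when $\theta_w\ne\theta_s$. Indeed, either the sonic arc has positive length, or $x$ is bounded below.

If the vorticity vanished identically, the formula $\omega=-\ell'H_\tau/a$ would give $H\equiv H_2$. Then $h^o\equiv h_2$ by the maximum principle, contradicting $\mathfrak a\gtrsim\mathfrak s>0$.

Finally, let $\theta_w\to\pi/2$, so that $\sigma\to0$. By (6.9) and Step 1 of Lemma 8.1, the shock straightens and the outer flow converges to the normal reflection. The estimates in the proof of Proposition 8.2 show that the inner flow does too. This proves property 4. ∎

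## Appendix: Estimates for Elliptic and Transport Equations

**Lemma A.1.** *Let $\mathcal O$ be a Lipschitz domain and $Q$ a unit square. Let $V\in C^1\cap W^{2,2}$ on $\overline{\mathcal O}\cap Q$ satisfy*
$$|\tilde a:D^2V|\le C_0(|\nabla V|+|\nabla V|^2),$$
*where $\tilde a$ is measurable and uniformly elliptic. Suppose that, on $\partial\mathcal O$, $\nabla V$ is parallel to a continuous unit field whose tangential derivative is at most $C_0(1+|\nabla V|)$. Then*
$$|\nabla V|\le C\operatorname{osc}_QV\qquad\text{on }\tfrac12Q .$$
*The constant depends only on $C_0$, the ellipticity, the Lipschitz constant, and a modulus of continuity of $V$.*

*Proof.* Suppose first that $|\nabla V|\le2$. Then the angle of the unit field has a Lipschitz extension $\beta$. The function $f=(V_{X_1}-iV_{X_2})e^{i\beta}$ is real on the boundary and satisfies
$$|f_{\bar X}|\le k_0|f_X|+C|f|,\qquad k_0<1 .$$
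Flatten the boundary by a bi-Lipschitz map and reflect. The Hölder estimate for such inequalities [1; 16, Chapter 12] bounds $\|f\|_{C^\alpha}$ locally by $C\sup|f|$. Interpolation then gives the asserted estimate.

In general, choose a point maximizing $\operatorname{dist}(\cdot,\partial Q)\,|\nabla V|$, and rescale lengths by the value of $|\nabla V|$ there. If the maximum were large, the rescaled function would have gradient at most $2$ on a unit square, and equal to $1$ at its center. By the modulus of continuity, its oscillation would be small. This contradicts the first case. So the gradient is locally bounded, and the first case applies. ∎

**Lemma A.2.** *Let $|\tilde a-I|\le M_0^2$ and $3/2\le s\le2+\theta_w/\pi$. In $S$, the problem*
$$\tilde a:Du=f_1,\qquad \operatorname{curl}u=f_2,\qquad u\cdot\nu=0\ \text{ on the walls},\qquad u\cdot e_\varphi=0\ \text{ on }r=r_0$$
*has a unique solution, and $\|Du\|_{L^s}\le C\|(f_1,f_2)\|_{L^s}$, with $C$ independent of $\theta_w$ and $r_0$. The estimate holds in $L^{2,\infty}$ with constant $C/\theta_w$.*

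Nonzero boundary data are treated by subtracting an extension.

*Proof.* By perturbation we may take $\tilde a=I$. Writing $u=\nabla\phi_1+\nabla^\perp\phi_2$ reduces the problem to Poisson equations with Dirichlet or Neumann conditions.

Map $S$ onto a half-disc by $w=\xi^\alpha$, after a rotation, and reflect. With $\beta=2\theta_w/\pi$,
$$\int|D_\xi^2\phi|^s\,d\xi\lesssim\int\Big(|D_w^2\phi|+\beta\,\frac{|\nabla_w\phi|}{|w|}\Big)^s|w|^{\beta(s-1)}\,dw .$$
The weight is uniformly of Muckenhoupt class $A_s$. So the weighted Calderón–Zygmund inequality controls the first term. For the second, Hardy's inequality has constant $s/(2-s+\beta(s-1))\lesssim1/\beta$. This proves the $L^s$ estimate. The $L^{2,\infty}$ estimate follows by Marcinkiewicz interpolation between the endpoint exponents. ∎

**Lemma A.3.** *Let $\mathbf m\in W^{1,p}(S)$, $p>2$, be tangent to the walls and point strictly inward on $r=r_0$. Suppose $\operatorname{div}\mathbf m=-2\rho$, with $\rho$ continuous and positive. For each bounded inflow datum $w_0$, the equation*
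$$\mathbf m\cdot\nabla w+\rho w=0$$
*has a unique bounded weak solution. Such solutions obey the chain rule and the comparison principle. They converge strongly in $L^2$ when $\mathbf m$ converges weakly in $W^{1,p}$, $\rho$ converges uniformly, and the data converge uniformly, within this class.*

*Proof.* For Sobolev fields with bounded divergence on Lipschitz domains, bounded weak solutions exist, have traces, and satisfy the chain rule up to the boundary; see DiPerna–Lions [12] and Boyer [3]. Applying the chain rule to $w^2$ gives
$$4\int_S\rho w^2=\int_{r=r_0}w_0^2\,|\mathbf m\cdot e_r| .$$
This proves uniqueness, and the same identity for $w_+$ gives comparison. Weak limits solve the limiting problem, and the identity shows that the norms converge. Hence the convergence is strong. ∎

## References

1. K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
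2. M. Bae, G.-Q. Chen, M. Feldman, Regularity of solutions to regular shock reflection for potential flow, *Invent. Math.* 175 (2009).
3. F. Boyer, Trace theorems and spatial continuity properties for the solutions of the transport equation, *Differential Integral Equations* 18 (2005).
4. S. Čanić, B. L. Keyfitz, E. H. Kim, Free boundary problems for nonlinear wave systems: Mach stems for interacting shocks, *SIAM J. Math. Anal.* 37 (2006).
5. G.-Q. Chen, X. Deng, W. Xiang, Shock diffraction by convex cornered wedges for the nonlinear wave system, *Arch. Ration. Mech. Anal.* 211 (2014).
6. G.-Q. Chen, M. Feldman, Global solutions of shock reflection by large-angle wedges for potential flow, *Ann. of Math.* 171 (2010); arXiv:0708.2540.
7. G.-Q. Chen, M. Feldman, *The Mathematics of Shock Reflection-Diffraction and von Neumann's Conjectures*, Princeton, 2018.
8. G.-Q. Chen, M. Feldman, W. Xiang, Convexity of self-similar transonic shocks and free boundaries for the Euler equations for potential flow, *Arch. Ration. Mech. Anal.* 238 (2020).
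9. G.-Q. Chen, M. Feldman, W. Xiang, Low regularity of self-similar solutions of two-dimensional Riemann problems with shocks for the isentropic Euler system, *Ann. PDE* 12 (2026); arXiv:2504.07034.
10. H. Choi, Self-similar solutions of the two-dimensional incompressible Euler equation from large initial data, arXiv:2607.19700.
11. C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.
12. R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).
13. V. Elling, Regular reflection in self-similar potential flow and the sonic criterion, *Commun. Math. Anal.* 8 (2010).
14. V. Elling, Counterexamples to the sonic criterion, *Arch. Ration. Mech. Anal.* 194 (2009).
15. V. Elling, T.-P. Liu, Supersonic flow onto a solid wedge, *Comm. Pure Appl. Math.* 61 (2008).
16. D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
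17. A. Granas, J. Dugundji, *Fixed Point Theory*, Springer, 2003.
18. J. K. Hunter, J. B. Keller, Weak shock diffraction, *Wave Motion* 6 (1984).
19. J. B. Keller, A. Blank, Diffraction and reflection of pulses by wedges and corners, *Comm. Pure Appl. Math.* 4 (1951).
20. T. Levi-Civita, Scie e leggi di resistenza, *Rend. Circ. Mat. Palermo* 23 (1907).
21. C. S. Morawetz, Potential theory for regular and Mach reflection of a shock at a wedge, *Comm. Pure Appl. Math.* 47 (1994).
22. D. Serre, Shock reflection in gas dynamics, in *Handbook of Mathematical Fluid Dynamics*, Vol. 4, Elsevier, 2007.
23. J. von Neumann, *Oblique Reflection of Shocks*, Explosives Research Report 12, Navy Department, 1943.
24. Y. Zheng, Two-dimensional regular shock reflection for the pressure gradient system of conservation laws, *Acta Math. Appl. Sin. Engl. Ser.* 22 (2006).
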